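\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{note}{Notation}

\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mc}{\mathcal}
\newcommand{\y}{\mathbf y}
\newcommand{\h}{\mathbf h}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\numberwithin{equation}{section}

\begin{document}
\title[Convolutions to large spaced moduli]{Convolutions in arithmetic
progressions to large spaced moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an integer polynomial of degree $d$ with positive leading
coefficient. We prove an estimate of Bombieri--Vinogradov type, with the
maximum over residue classes, for the moduli $f(k)\le x^{1/2+\delta}$,
where $\delta=\delta(d)>0$. It applies to the convolution of two arbitrary
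bounded sequences whose lengths lie slightly to either side of $x^{1/2}$.
We deduce that sifted numbers and smooth numbers have level of distribution
greater than $1/2$ along the values of $f$, and that for almost all $k$
every reduced class modulo $q=f(k)$ contains a product of two primes not
exceeding $q^{2-\delta}$. These results are unconditional, and go beyond
the range given by the generalized Riemann hypothesis.
\end{abstract}

\maketitle

\section{Introduction}

Let $f\in\Z[X]$ have degree $d\ge1$ and positive leading coefficient, and put
\[
S_f(Q)=\{f(k): k\in\mathbb N,\ Q<f(k)\le 2Q\}.
\]
For a finitely supported sequence $\gamma$, $D\ge1$ and $(a,q)=1$, let
\begin{gather*}
E_D(\gamma;q,a)=\frac1{\phi(q)}\sum_{\substack{\chi\bmod q\\ C(\chi)>D}}
\overline\chi(a)\sum_\ell\gamma_\ell\,\chi(\ell),\\
E_D(\gamma,q)=\max_{(a,q)=1}|E_D(\gamma;q,a)|,
\end{gather*}
where $C(\chi)$ is the conductor of $\chi$. Thus $E_1(\gamma;q,a)$ is the
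usual error term for $\gamma$ in the class $a \bmod q$. When $\gamma$ is
supported on $[1,x]$, one asks how large $Q$ may be taken in the estimate
\begin{equation}\label{eq:BV}
\sum_{q\in S_f(Q)}E_1(\gamma,q)\ll_A x\,Q^{1/d-1}(\log x)^{-A}\qquad(A>0).
\end{equation}

For the von Mangoldt function and $d\ge2$, the range $Q\le x^{\theta-\eps}$
was obtained with $\theta=1/4$ by Elliott \cite{ell}, with $\theta=8/19$ by
Mikawa and Peneva \cite{mp}, and with $\theta=9/20$ by Baker \cite{bak1}.
For $f(X)=X^2$, Baker \cite{bak3} reached $\theta=1/2$. The generalized
Riemann hypothesis gives $\theta=1/2$ for every $f$, and a proof of that
hypothesis by Alp\"oge has recently been announced (see \cite{liu}; we make
no use of it). The question that remains is whether spaced moduli can be
taken beyond $x^{1/2}$.

The known ways of passing $x^{1/2}$ restrict either the residue class or
the factorization of the modulus. See \cite{bfi,zha} for primes, \cite{fr}
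for unbalanced convolutions and \cite{dra,pas,yan} for smooth numbers.
Products of two primes are also the subject of the recent preprint
\cite{two}. The two results closest to ours are the following. Maynard
\cite[Proposition 5.1]{may} has a bilinear estimate with the maximum over
residue classes, on average over all moduli having a factor of convenient
size. Merikoski \cite{mer} has a bilinear estimate for a fixed class and
moduli that are squares of smooth numbers. In both arguments many moduli
share one large factor, which is not the case for the values of a general
polynomial. We pass $x^{1/2}$ for every $f$, with no condition on the
residue classes or on the factors of $f(k)$.

\begin{thm}\label{thm1}
There are positive numbers $\sigma$ and $c$, depending only on $d$, with
the following property. Let $0<\eps\le\sigma$, $MN=x$, and
\[
x^{1/2+\eps}\le M\le x^{1/2+\sigma},\qquad 1\le Q\le x^{1/2+\eps/100},
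\qquad 1\le D\le x^{\eps/2}.
\]
Let $\alpha_n$ $(1\le n\le N)$ and $\beta_m$ $(1\le m\le M)$ be complex
numbers of modulus at most $1$, and let $\alpha*\beta$ be their Dirichlet
convolution. Then
\[
\sum_{q\in S_f(Q)}E_D(\alpha*\beta,q)\ll_{f,\eps}x\,Q^{1/d-1}D^{-c}.
\]
\end{thm}

In applications $D$ is a power of $\log x$, and the omitted characters are
handled by the Siegel--Walfisz theorem. In the next two theorems
$\delta=\sigma/400$.

\begin{thm}\label{thm2}
Let $2\le z\le x^\delta$. Let $\gamma$ be the indicator function either of
the integers in $[1,x]$ with no prime factor $\le z$, or of those with no
prime factor $>z$. Then \eqref{eq:BV} holds for $1\le Q\le x^{1/2+\delta}$.
\end{thm}

\begin{thm}\label{thm3}
Let $A>0$. For all but $O_{f,A}(X(\log X)^{-A})$ natural numbers $k\le X$,
every reduced residue class modulo $q=f(k)$ contains a product of two
primes $p_1p_2\le q^{2-\delta}$.
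\end{thm}

Since $A$ is arbitrary, Theorem \ref{thm3} also holds for almost all prime
values of $k$. For example, it covers almost all moduli $p$, $p^2$ or
$p^3+2$.

We do not obtain \eqref{eq:BV} for the primes themselves beyond $x^{1/2}$.
The usual decompositions of $\Lambda$ call for a long range of $M$, whereas
our $\sigma$ is extremely small. Moreover, for $d\ge 2$, Theorem \ref{thm1}
is false with any $\sigma>1/(2d)$. To see this take $Q=x^{1/2}$,
$M=x^{1/2+s}$ with $1/(2d)<s<1/2$, and $\alpha_n=1$. Let $\beta$ be the
indicator function of the $m\le M$ such that $mn\equiv1\pmod q$ for some
$n\le N$ and $q\in S_f(Q)$. These $m$ have density $O(x^{1/(2d)-s})$, so
$E_D(\alpha*\beta;q,1)\gg x/(Q\log x)$ for every $q\in S_f(Q)$ when $D$ is
a power of $\log x$.

The main step in the proof of Theorem \ref{thm1} is Lemma \ref{lem8}. Write
$M\asymp QK$ and $N\asymp Q/L$. We have to show that $\beta$ is unbiased in
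most of the classes $a\overline n\bmod q$ with $n\le N$, and these form a
set of density $1/L$. A mean square estimate shows at best that the biased
classes have density $1/K$. This suffices only for $L<K$, that is,
$Q<x^{1/2}$. Lemma \ref{lem8} allows $L=K^{31/30}$. A bias in the classes
$a\overline n$ would make a fourth moment large, and so produce a
correlation with an average over progressions whose differences are values
of $f$. We show that such averages cannot distinguish the classes
$a\overline n$ from the set of all reduced classes.

Several of the tools come from other subjects. The orthogonality of a
pseudorandom majorant to dual functions is an idea of Green and Tao
\cite{gt1}, extended to polynomial progressions by Tao and Ziegler
\cite{tz}. Lemma \ref{lem4} is a form of Bergelson's PET induction
\cite{ber}. For prime $q$, the Gowers uniformity of $e(a\overline m/q)$,
which underlies Lemma \ref{lem3}, is in \cite{fkm}. The use of
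Ionescu--Wainger projections alongside polynomial progressions follows
\cite{kmt}, and we need the version of \cite{kmpww}. Transference arguments
also motivate \cite{may}, though the method there is different.

\begin{note}
We put $e(\theta)=e^{2\pi i\theta}$, and $\|\theta\|$ is the distance from
$\theta$ to $\Z$. The inverse of $m$ modulo $q$ is $\overline m$. A function
is \emph{$1$-bounded} if its modulus is at most $1$. Implied constants may
depend on $f$, and on $\eps$ and $A$ where these occur. We take $x$ to be
large.

Theorem \ref{thm1} is trivial for bounded $Q$, because $E_D(\gamma,q)=0$ for
$D\ge q$. So in Sections \ref{sec2}--\ref{sec5} we take $Q$ to be large.
Then $f$ maps an interval $I$ of $Y\asymp Q^{1/d}$ integers bijectively onto
$S_f(Q)$, and consecutive members of $S_f(Q)$ differ by $\asymp Q/Y$. We
write $\E_q$ for the average over $q\in S_f(Q)$. The Fej\'er kernel
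\[
\mc F_H(\theta)=\sum_{|h|<H}\Bigl(1-\frac{|h|}H\Bigr)e(h\theta)
\qquad(H\in\mathbb N)
\]
satisfies $0\le\mc F_H\le H$, and $\mc F_H(\theta)\ge H/3$ for
$\|\theta\|\le1/(2H)$.
\end{note}

\section{The large sieve for polynomial moduli}\label{sec2}

\begin{lem}\label{lem1}
There is a constant $C_1=C_1(d)\ge1$ with the following property. If
$0<\eta\le1/2$ and $|\E_q\,e(\theta q)|\ge\eta$, then there are integers
$u$, $r$ with
\[
1\le r\ll\eta^{-C_1},\qquad |r\theta-u|\ll\eta^{-C_1}Q^{-1}.
\]
\end{lem}

\begin{proof}
We use Weyl's inequality in the form \cite[Lemma 4.4]{gt2}: if a real
polynomial $g$ of degree $d$ has leading coefficient $\lambda$ and
$|\sum_{1\le y\le Y}e(g(y))|\ge\eta Y$, then
$\|k\lambda\|\ll\eta^{-C_1}Y^{-d}$ for some $1\le k\ll\eta^{-C_1}$. Apply
this to a translate of $\theta f$.
\end{proof}

The next lemma is a mean square estimate of the kind used in \cite{ell,mp}.

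\begin{lem}\label{lem2}
There is a constant $c_1=c_1(d)>0$ such that, if $\beta$ is $1$-bounded and
supported on $[1,M]$, and $1\le D\le M/Q$, then
\[
\E_q\sum_{\substack{b\bmod q\\(b,q)=1}}|E_D(\beta;q,b)|^2
\ll M^2Q^{-1}D^{-c_1}.
\]
\end{lem}

\begin{proof}
Put $S(\theta)=\sum_m\beta_me(m\theta)$. Let $\mc H_q$ be the set of
fractions $h/q \bmod 1$ whose denominator in lowest terms exceeds $D$.
Suppose that $C(\chi)>D$ and that $h/q$ has denominator $r\le D$ in lowest
terms. There is a unit $t\equiv1\pmod r$ with $\chi(t)\ne1$, and the
substitution $b\mapsto tb$ shows that $\sum_{b\bmod q}\chi(b)e(-hb/q)=0$.
Hence $\chi$ lies in the span of the functions $e(hb/q)$ with
$h/q\in\mc H_q$. By Bessel's inequality,
\[
\sum_{(b,q)=1}|E_D(\beta;q,b)|^2
=\frac1{\phi(q)}\sum_{C(\chi)>D}\Bigl|\sum_m\beta_m\chi(m)\Bigr|^2
\le\frac1q\sum_{h/q\in\mc H_q}|S(h/q)|^2 .
\]
Let $\mc N(\theta)$ count the pairs $q\in S_f(Q)$, $h/q\in\mc H_q$ with
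$\|h/q-\theta\|\le1/M$. The large sieve \cite[Theorem 2.1]{mont} gives
\[
\sum_{q\in S_f(Q)}\ \sum_{h/q\in\mc H_q}|S(h/q)|^2
\ll M^2\max_\theta\mc N(\theta),
\]
so it remains to prove that $\mc N(\theta)\ll YD^{-c_1}$.

Each $q$ contributes $O(1)$ to $\mc N(\theta)$, and nothing if $D\ge2Q$. We
may therefore suppose that $D$ is large and $D<2Q$. Each $q$ is now counted
at most once. Put $C=C_1+1$, $c_1=1/(2d(C+1))$ and $\eta=D^{-c_1}$, and
suppose that $\mc N(\theta)\ge\eta Y$. Every $q$ that is counted has
$\|\theta q\|\le2/D$. With $H=\lceil6/\eta\rceil$ we get
$\E_q\mc F_H(\theta q)\ge2$, and so $|\E_q\,e(j\theta q)|\ge1/(2H)$ for some
$1\le j<H$. Lemma \ref{lem1} yields integers $u$, $r$ with
\[
1\le r\ll\eta^{-C},\qquad|r\theta-u|\ll\eta^{-C}Q^{-1}.
\]
In particular $r\le D/4$.

For a pair that is counted, choose $h$ with $|h/q-\theta|\le1/M$ and put
$t=rh-uq$. Then $t\neq0$, since $h/q\in\mc H_q$, and
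\[
|t-(r\theta-u)q|\le2r/D\le1/2 .
\]
It follows that $t\ll\eta^{-C}$ and $|r\theta-u|\ge1/(4Q)$. For given $t$,
the modulus $q$ is thus confined to an interval of length $16rQ/D$. Hence
\[
\eta Y\ll\eta^{-C}(1+\eta^{-C}Y/D).
\]
This gives $\eta^{2C+1}\ll D^{-1/d}=\eta^{2C+2}$, which is impossible for
large $D$.
\end{proof}

\section{Kloosterman fractions and polynomial progressions}\label{sec3}

For a function $F$ on $\Z$, let $\Delta_bF(m)=F(m+b)\overline{F(m)}$.

\begin{lem}\label{lem3}
Let $2\le q\le M$ and $(a,q)\le B$. Put $\xi(m)=e(a\overline m/q)$ if
$1\le m\le M$ and $(m,q)=1$, and $\xi(m)=0$ otherwise. Let $s\ge0$, and let
$b_1,\dots,b_s$ be integers in $[1,B]$. Then for all real $\theta$,
\[
\sum_m\Delta_{b_1}\cdots\Delta_{b_s}\xi(m)\,e(\theta m)
\ll_s MBq^{-2^{-s-4}}.
\]
\end{lem}

\begin{proof}
Put $n=2^{s+1}$, and $b_J=\sum_{j\in J}b_j$ for $J\subseteq\{1,\dots,s\}$.
For $t\in\Z$ let
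\[
R(X)=tX+a\sum_J\frac{(-1)^{s-|J|}}{X+b_J},\qquad
\Sigma(t)=\sum_{\substack{m\bmod q\\(m+b_J,q)=1\ \text{for all }J}}
e\Bigl(\frac{R(m)}q\Bigr).
\]
By completion, the sum in the lemma is $\ll(M/q+\log q)\max_t|\Sigma(t)|$.
It is therefore enough to show that
\begin{equation}\label{eq:complete}
\Sigma(t)\ll_sBq^{1-1/(4n)}.
\end{equation}
The polynomial $G(X)=R'(X)\prod_J(X+b_J)^2$ has integer coefficients and
degree at most $n$, and
\[
G(0)=\pm a\prod_{J\ne\emptyset}b_J^2,\qquad (G(0),q)\le((s+1)B)^n .
\]
By the Chinese remainder theorem, $\Sigma(t)$ is a product of similar sums
to the moduli $p^k\,\|\,q$, with $R$ multiplied by a unit. Write
$p^v=(G(0),p^k)$. Then \eqref{eq:complete} follows once each of these sums
is shown to be
\[
\ll_s p^{\,k-(k/3-v)/n}.
\]
This is trivial unless $v<k/3$, which we now assume.

If $k=1$, then $p\nmid G(0)$, so $R$ has a simple pole at $0$ modulo $p$.
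Weil's bound for rational functions (see \cite{mm}) gives $O_s(p^{1/2})$.

If $k\ge2$, put $j=\lfloor k/2\rfloor\ge k/3$. We have
\[
R(m+p^{k-j}u)\equiv R(m)+R'(m)p^{k-j}u\pmod{p^k}.
\]
On summing over $u\bmod p^j$, only the $m$ with $p^j\mid G(m)$ survive. Let
$l=\lceil(j-v)/n\rceil$. If $n+1$ such $m$ were pairwise incongruent modulo
$p^l$, Lagrange interpolation at these points would give
$p^{\,j-n(l-1)}\mid G(0)$. This is impossible, since $v<j-n(l-1)\le k$. So
the surviving $m$ lie in at most $n$ classes modulo $p^l$, and the sum is at
most $np^{k-l}$ in modulus, as required.
\end{proof}

In the next lemma $\E_\y$ is the average over $\y=(y_1,y_2)\in I^2$.

\begin{lem}\label{lem4}
For $n\ge1$ there is a constant $C=C(n,d)$ with the following property. Let
$0<\eta\le1/2$ and $Y\ge\eta^{-C}$. Let $p_1,\dots,p_n\in\Z[y_1,y_2]$ be
nonconstant, of degree at most $d$, with coefficients in $[-B,B]$. Let
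$\xi,g_1,\dots,g_n$ be $1$-bounded functions, each supported on at most $M$
integers, such that
\[
\Bigl|\sum_m\xi(m)\,\E_\y\prod_{i=1}^ng_i(m+p_i(\y))\Bigr|\ge\eta M .
\]
Then there are $s\le C$ and integers $b_1,\dots,b_s$ in $[1,B\eta^{-C}]$ with
\[
\Bigl|\sum_m\Delta_{b_1}\cdots\Delta_{b_s}\xi(m)\Bigr|\ge\eta^CM .
\]
\end{lem}

\begin{proof}
By a \emph{system} we mean a list $P_0,\dots,P_t$ $(t\ge0)$ of nonconstant
polynomials in $\Z[y_1,y_2]$ such that $P_0$ has the largest degree and
$P_0-P_i$ is nonconstant for $i\ge1$. We consider inequalities
\begin{equation}\label{eq:pet}
\sum_m|\E_\y F_\y(m)|^2\ge\lambda M,\qquad
F_\y(m)=\Phi(m+P_0(\y))\prod_{i=1}^tG_i(m+P_i(\y)),
\end{equation}
in which $\Phi$ and the $G_i$ are $1$-bounded and each is supported on at
most $M$ integers.

To start, let $p_1$ have the largest degree among the $p_i$, and replace $m$
by $m-p_1(\y)$ in the hypothesis. The Cauchy--Schwarz inequality removes the
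factors for which $p_i-p_1$ is constant. We obtain \eqref{eq:pet} with
$\Phi=\xi$, $P_0=-p_1$ and $\lambda=\eta^2$.

Suppose now that \eqref{eq:pet} holds for some system, and let
$e_0=\deg P_0$. Averaging over shifts of $\y$ by $\mathbf u\in[1,H]^2$ and
applying the Cauchy--Schwarz inequality, we find that
\[
\lambda M\le\E_{\mathbf u,\mathbf v\in[1,H]^2}
\Bigl|\E_\y\sum_mF_{\y+\mathbf u-\mathbf v}(m)\overline{F_\y(m)}\Bigr|
+O(HM/Y).
\]
Call $\h\in\Z^2$ \emph{generic} if, as polynomials in $\y$,
\begin{enumerate}
\item[(a)] $P_0(\y+\h)-P_0(\y)$ is nonzero and of degree $e_0-1$;
\item[(b)] $P_0(\y+\h)-P_i(\y)$ is nonconstant for $1\le i\le t$.
\end{enumerate}
Each of these $t+1$ conditions holds outside the zero set of a nonzero
polynomial in $\h$ of degree at most $d$. For (b), this is because the
condition holds at $\h=\mathbf 0$. So $\mathbf u-\mathbf v$ is generic for
all but a proportion $(t+1)d/H$ of the pairs. Take
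$H=\lceil4(t+1)d/\lambda\rceil$. If $\lambda Y/H$ is large, there is a
generic $\h\in[-H,H]^2$ with
\begin{equation}\label{eq:vdc}
\Bigl|\E_\y\sum_mF_{\y+\h}(m)\overline{F_\y(m)}\Bigr|\ge\lambda M/2 .
\end{equation}
When $e_0=1$, let $b$ be the nonzero integer $P_0(\y+\h)-P_0(\y)$. If
$e_0=1$ and $t=0$, then \eqref{eq:vdc} reads
$|\sum_m\Delta_b\Phi(m)|\ge\lambda M/2$, and we stop.

Otherwise choose a member $P_*$ of the system of least degree. If possible,
choose it so that its leading form (its homogeneous part of top degree)
differs from that of $P_0$. Replace $m$ by $m-P_*(\y)$ in \eqref{eq:vdc}.
The polynomials that occur are
\[
P_i^+=P_i(\y+\h)-P_*(\y),\qquad P_i^-=P_i(\y)-P_*(\y)\qquad(0\le i\le t).
\]
We claim that $P_0^+$ is nonconstant and has the largest degree among them.
If the leading forms of $P_*$ and $P_0$ differ, then $\deg P_0^+=e_0$ and
this is clear. If not, all the $P_i$ have the same leading form. Then
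$e_0\ge2$, since $e_0=1$ would force $t=0$. All the $P_i^\pm$ have degree at
most $e_0-1$, and $\deg P_0^+=e_0-1$ by (a), provided that we take
$P_*=P_0$, as we may in this case.

By (a) and (b), $P_0^+$ differs from each of the other $P_i^\pm$ by a
nonconstant polynomial, except that $P_0^+-P_0^-=b$ when $e_0=1$. In that
case we merge the two factors involving $\Phi$ into
$\Delta_b\Phi(m+P_0^-(\y))$. When $e_0\ge2$ we treat $\overline\Phi$ as one
of the $G_i$. At least one $P_i^-$ is zero, and we remove the factors with
constant polynomials by the Cauchy--Schwarz inequality. This gives
\eqref{eq:pet} for a new system, with $\lambda^2/4$ in place of $\lambda$,
and with $\Phi$ either unchanged or replaced by $\Delta_b\Phi$. The number
of polynomials has at most doubled, and the bound for their coefficients has
been multiplied by $O_d(H^d)$.

It remains to bound the number of steps. Let $w_j$ be the number of distinct
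leading forms of degree $j$ in a system. A step leaves $w_j$ unchanged for
$j>\deg P_*$ and lowers it by one for $j=\deg P_*$. So the weight
$(w_d,\dots,w_1)$ decreases in the lexicographic order, which is a
well-ordering. For a given number of polynomials, only finitely many weights
can occur at the next step. By induction on the weight, the process stops
after $O_{n,d}(1)$ steps.

Consequently every $\lambda^{-1}$ and $H$ that occurs is at most
$\eta^{-O_{n,d}(1)}$, and every $|b|$ is at most $B\eta^{-O_{n,d}(1)}$. The
conditions on $Y$ hold if $C$ is large. Finally, $\Delta_{-b}\Phi$ is a
translate of $\overline{\Delta_b\Phi}$, so each $b$ may be replaced by $|b|$.
\end{proof}

\section{The large sieve on a thin set of residue classes}\label{sec4}

In this section $K$ is a large odd integer, $L$ is a positive integer, and
\begin{equation}\label{eq:par}
K\le Q^\kappa,\qquad L\le K^{31/30},\qquad QK/4\le M\le QK/2,
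\end{equation}
where $\kappa\in(0,1)$ is sufficiently small in terms of $d$. We put
\[
Z=K^{1/30},\qquad R=K^{C_1+2}.
\]
For functions on $\Z$ we use the normalizations
\[
\ip FG=\frac1M\sum_mF(m)\overline{G(m)},\qquad
\|F\|_p^p=\frac1M\sum_m|F(m)|^p .
\]
The operator
\[
T_qF(m)=\frac1K\sum_{|k|<K/2}F(m+kq)
\]
is self-adjoint and does not increase any of these norms.

Fix a smooth even function $w:\mathbb R\to[0,1]$, equal to $1$ on $[-1,1]$
and supported on $[-2,2]$. For $\tau>0$ let
\[
\varpi_\tau(\theta)=\sum_{1\le r\le R}\ \sum_{\substack{u\in\Z\\(u,r)=1}}
w\Bigl(\frac{\theta-u/r}\tau\Bigr).
\]

\begin{lem}\label{lem5}
For each even integer $p\ge2$ there is a constant $C(p)$ such that, if
$R\ge100$ and $0<\tau\le R^{-C(p)}$, the operator with Fourier multiplier
$\varpi_\tau$ has norm $O_{p,\eta}(R^\eta)$ on $\ell^p(\Z)$ for every
$\eta>0$.
\end{lem}

\begin{proof}
Apply the Ionescu--Wainger theorem for canonical fractions of Kosz, Mirek,
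Peluse, Wan and Wright \cite[Theorem 3.3]{kmpww} to the multiplier
$w(\cdot/\tau)$, which has norm $O(1)$ on $L^p(\mathbb R)$. See also
\cite[Theorem 4.13]{mir}.
\end{proof}

Let $\Pi$ be the operator with multiplier $\varpi=\varpi_{R/Q}$, and let
$\Pi'F=F-\Pi F$. Since $\kappa$ is small, the terms of $\varpi$ have
disjoint supports, and $0\le\varpi\le1$. Thus $\Pi$ and $\Pi'$ are
self-adjoint contractions of $\ell^2(\Z)$, and they commute with $T_q$. Each
is convolution with a real kernel whose absolute values have sum $O(R^2)$.

\begin{lem}\label{lem6}
For $F\in\ell^2(\Z)$ we have
\begin{gather}
\|\Pi'F\|_p^p\ll Z\|F\|_p^p\qquad(p=4,\,6,\,126),\label{eq:Lp}\\
\E_q\|T_q\Pi'F\|_2^2\le2K^{-1}\|\Pi'F\|_2^2 .\label{eq:minor}
\end{gather}
\end{lem}

\begin{proof}
Lemma \ref{lem5} gives \eqref{eq:Lp}. If $\varpi(\theta)\ne1$, then Lemma
\ref{lem1} shows that $|\E_q\,e(j\theta q)|\le1/K$ for $0<|j|<K$. Expanding
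the square, we obtain
\[
\E_q\Bigl|\frac1K\sum_{|k|<K/2}e(kq\theta)\Bigr|^2\le\frac2K
\]
for such $\theta$. Now \eqref{eq:minor} follows from Parseval's identity.
\end{proof}

For each $q\in S_f(Q)$ let $a_q$ be an integer coprime to $q$. Let $\one_q$
be the indicator function of $\{1\le m\le M:(m,q)=1\}$, and put
\[
\nu_q(m)=\one_q(m)\,\mc F_L(a_q\overline m/q),\qquad\nu=\E_qT_q\nu_q .
\]
Thus $0\le\nu_q\le L$. By a \emph{dual function} we mean a function
\[
m\mapsto\E_q\prod_{i=1}^ng_i(m+k_iq),
\]
where $1\le n\le125$, the $k_i$ are integers with $0<|k_i|<K$, and each
$g_i$ is $1$-bounded and supported on at most $M$ integers. A function is
\emph{basic} if it is an exponential $e(\theta m)$, a dual function, or a
product of two dual functions. The \emph{mass} of a linear combination,
which may be a series or an integral, is the total absolute value of its
coefficients. A function is \emph{tame} if it is a combination of basic
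functions of mass $O(R^{20})$.

Translates of dual functions are dual functions, so $T_q$ preserves
tameness. We also note that, since $\int_0^1\varpi^2\ll R^3/Q$,
\begin{equation}\label{eq:mass}
T_q\Pi F\text{ and }\Pi F\text{ are combinations of exponentials of mass }
\ll R^{2}\|F\|_2 .
\end{equation}
This follows from Fourier inversion and the Cauchy--Schwarz inequality.

\begin{lem}\label{lem7}
If $F$ is tame and $q\in S_f(Q)$, then
\[
\ip{\nu_q}F=\ip{\one_q}F+O(K^{-10}).
\]
\end{lem}

\begin{proof}
The function $\nu_q-\one_q$ is a combination, of mass at most $L$, of the
functions $\xi$ of Lemma \ref{lem3} with $a=ha_q$, $0<|h|<L$. For these,
$(a,q)\le L\le K^2$. Put $\eta=R^{-30}$. It suffices to show that
$|\sum_m\xi(m)F(m)|<\eta M$ for every basic $F$. For an exponential this is
Lemma \ref{lem3} with $s=0$.

Any other basic function has the shape treated in Lemma \ref{lem4}, with at
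most $250$ polynomials, each of the form $k_if(y_1)$ or $k_if(y_2)$. Their
coefficients are $O(K)$. Let $C$ be the largest of the constants $C(n,d)$
with $n\le 250$. Then $Y\ge\eta^{-C}$, since $\kappa$ is small. If our
inequality failed, Lemmas \ref{lem4} and \ref{lem3} would give
\[
\eta^C\ll K^2\eta^{-C}Q^{-2^{-C-4}} .
\]
This contradicts $K\le Q^\kappa$ when $\kappa$ is small.
\end{proof}

Lemma \ref{lem7} shows that $\|\nu_q\|_1\ll1$ and $\|\nu\|_1\ll1$. Applied
to $F$ and to $T_qF$, it also gives
\begin{equation}\label{eq:major}
\ip{\nu_q}F,\ \ip\nu F\le\|F\|_1+O(K^{-10})\qquad(F\ge0\text{ tame}).
\end{equation}

\begin{lem}\label{lem8}
Let $\beta$ be $1$-bounded and supported on $[1,M]$. Then
\[
\E_q\ip{\nu_q}{|T_q\Pi'\beta|}\ll K^{-1/120}.
\]
\end{lem}

\begin{proof}
We may suppose that $\beta$ is real. All functions below are then real. Put
\[
\psi=\E_qT_q\bigl(\nu_q\operatorname{sgn}(T_q\Pi'\beta)\bigr).
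\]
The quantity to be estimated is $\ip\psi{\Pi'\beta}$. The function $\psi$ is
supported on $O(M)$ integers, and $|\psi|\le\nu$. By H\"older's inequality,
\begin{equation}\label{eq:holder}
|\ip\psi F|\le\E_q\ip{\nu_q}{|T_qF|}
\ll\bigl(\E_q\ip{\nu_q}{|T_qF|^p}\bigr)^{1/p}\qquad(p=2,\,4).
\end{equation}

\smallskip\noindent\emph{Step 1: truncation of $\psi$.}
Let $\|F\|_2=1$. By \eqref{eq:mass}, $(T_q\Pi F)^2$ is tame. So
\eqref{eq:major} and \eqref{eq:minor} give
\[
\E_q\ip{\nu_q}{(T_qF)^2}\ll1+L\,\E_q\|T_q\Pi'F\|_2^2\ll Z .
\]
By \eqref{eq:holder} and duality,
\begin{equation}\label{eq:psi}
\|\psi\|_2^2\ll Z .
\end{equation}
Write $\psi=\psi_1+\psi_2$, where $\psi_1$ is the restriction of $\psi$ to
the set on which $|\psi|\le K^{1/6}$. From \eqref{eq:psi},
\begin{equation}\label{eq:psi2}
\|\psi_2\|_1\ll ZK^{-1/6},\qquad\|\psi_2\|_{4/3}\ll Z^{3/4}K^{-1/12}.
\end{equation}
We have $\ip{\psi_2}F^2\le\|\psi_2\|_1\ip\nu{F^2}$. Hence, by
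\eqref{eq:major},
\begin{equation}\label{eq:tail}
\ip{\psi_2}F\ll Z^{1/2}K^{-1/12}\|F\|_2+K^{-5}\qquad(F^2\text{ tame}).
\end{equation}
We now put
\[
\omega=\Pi'\psi_1,\qquad V=\E_q\|T_q\omega\|_4^4,\qquad
W=\E_q\|T_q\omega\|_6^6 .
\]

\smallskip\noindent\emph{Step 2: a bound for $W$ in terms of $V$.}
Let $\E_l$ denote the average over integers $|l|<K/2$. For such $l$,
\begin{equation}\label{eq:split}
T_qF(m+lq)=\frac{F(m)}K+T_{q,l}F(m),
\end{equation}
where
\[
T_{q,l}F(m)=\frac1K\sum_{\substack{|k|<K/2\\k\ne-l}}F(m+(k+l)q).
\]
Define
\[
\mc D_jF=\E_q\E_l\,(T_{q,l}F)^j\qquad(1\le j\le125).
\]
Suppose that $F$ is a combination of mass $B$ of $1$-bounded functions, each
supported on at most $M$ integers. On expanding the power, we see that
$\mc D_jF$ is a combination of dual functions of mass at most $B^j$.

Let $\rho=|\psi_1|$ and $\mu_j=\E_q\|T_q\rho\|_j^j$. For $F=\rho$ we may
take $B\ll K^{1/6}$, so $\mc D_j\rho$ is tame. Also $\rho\le\nu$ and
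$\rho/K\le1$. By \eqref{eq:split} and \eqref{eq:major},
\begin{align*}
\mu_{j+1}&=\ip\rho{\E_q\E_l(\rho/K+T_{q,l}\rho)^j}
\ll\|\rho\|_1+\ip\nu{\mc D_j\rho}\\
&\ll1+\|\mc D_j\rho\|_1\le1+\mu_j .
\end{align*}
Since $\mu_1=\|\rho\|_1\ll1$, we get $\mu_{126}\ll1$. Now
$T_q\omega=\Pi'T_q\psi_1$ and $|T_q\psi_1|\le T_q\rho$, so \eqref{eq:Lp}
gives $\E_q\|T_q\omega\|_{126}^{126}\ll Z$. The inequality
$u^6\le Zu^4+Z^{-60}u^{126}$ then yields
\begin{equation}\label{eq:W}
W\ll Z(V+K^{-2}).
\end{equation}

\smallskip\noindent\emph{Step 3: a bound for $V$.}
We have $V=\ip\omega{G^*}$, where
\[
G^*=\E_qT_q\bigl((T_q\omega)^3\bigr).
\]
We compare $G^*$ with $G=\mc D_3\omega$. For real $u$, $v$,
\[
u^3-(u-v)^3\ll u^2|v|+|v|^3\ll K^{-2/3}|u|^3+K^{4/3}|v|^3 .
\]
Take $u=T_q\omega(m+lq)$ and $v=\omega(m)/K$, and average over $q$ and $l$.
By \eqref{eq:Lp}, $\|\omega\|_6^6\ll ZK$, and so
\begin{equation}\label{eq:GG}
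\|G^*-G\|_2\ll K^{-2/3}W^{1/2}+Z^{1/2}K^{-7/6}.
\end{equation}
For $\|F\|_2=1$, the Cauchy--Schwarz inequality and \eqref{eq:minor} give
\[
\ip{\Pi'G^*}F=\E_q\ip{(T_q\omega)^3}{T_q\Pi'F}\ll K^{-1/2}W^{1/2}.
\]
Together with \eqref{eq:GG}, this shows that
\begin{equation}\label{eq:PG}
\|\Pi'G\|_2\ll K^{-1/2}W^{1/2}+Z^{1/2}K^{-7/6}.
\end{equation}

The function $\omega$ is a combination of translates of $\psi_1$ of mass
$O(R^2)$. Hence $\Pi'G$ and each $T_q\Pi'G$ are combinations of dual
functions of mass $O(K^{1/2}R^8)$, and their squares are tame. By
\eqref{eq:holder}, \eqref{eq:major} and a second use of \eqref{eq:minor},
\[
\ip\psi{\Pi'G}\ll\bigl(\E_q\|T_q\Pi'G\|_2^2+K^{-10}\bigr)^{1/2}
\ll K^{-1/2}\|\Pi'G\|_2+K^{-5}.
\]
Combining this with \eqref{eq:tail}, we obtain
\[
\ip\omega G=\ip{\psi-\psi_2}{\Pi'G}
\ll Z^{1/2}K^{-1/12}\|\Pi'G\|_2+K^{-5}.
\]
Also $\|\omega\|_2\le\|\psi\|_2\ll Z^{1/2}$. From \eqref{eq:GG},
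\eqref{eq:PG} and \eqref{eq:W}, therefore,
\begin{align*}
V=\ip\omega G+\ip\omega{G^*-G}
&\ll Z^{1/2}K^{-7/12}W^{1/2}+ZK^{-7/6}\\
&\ll ZK^{-7/12}V^{1/2}+ZK^{-7/6}.
\end{align*}
It follows that
\begin{equation}\label{eq:V}
V\ll Z^2K^{-7/6}.
\end{equation}

\smallskip\noindent\emph{Step 4: conclusion.}
Since $0\le1-\varpi\le1$, and $\psi_1$ and $\psi_2$ have disjoint supports,
\[
\|\omega\|_2^2\le\ip{\psi_1}\omega=\ip\psi\omega+\ip{\psi_2}{\Pi\psi_1}.
\]
By \eqref{eq:holder} with $p=4$, and \eqref{eq:V},
\[
\ip\psi\omega\ll(LV)^{1/4}\ll(Z^3K^{-1/6})^{1/4}=K^{-1/60}.
\]
The function $(\Pi\psi_1)^2$ is tame by \eqref{eq:mass} and \eqref{eq:psi}.
So \eqref{eq:tail} gives
\[
\ip{\psi_2}{\Pi\psi_1}\ll ZK^{-1/12}=K^{-1/20}.
\]
Thus $\|\omega\|_2\ll K^{-1/120}$. Finally, by \eqref{eq:psi2} and
\eqref{eq:Lp},
\begin{align*}
\ip\psi{\Pi'\beta}=\ip\omega\beta+\ip{\psi_2}{\Pi'\beta}
&\le\|\omega\|_2+\|\psi_2\|_{4/3}\|\Pi'\beta\|_4\\
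&\ll K^{-1/120}+ZK^{-1/12}\ll K^{-1/120}.\qedhere
\end{align*}
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec5}

We take $\sigma=\kappa/8$ and $c=\min(c_1/2,1/120)$. Write $M=x^{1/2+s}$, so
that $\eps\le s\le\sigma$ and
\begin{equation}\label{eq:sizes}
M/Q\ge x^{0.99s}\ge D,\qquad Q/N\le x^{1.01s}.
\end{equation}
Choose $a_q$ so that $E_D(\alpha*\beta,q)=|E_D(\alpha*\beta;q,a_q)|$. Since
\[
E_D(\alpha*\beta;q,a)=\sum_{(n,q)=1}\alpha_nE_D(\beta;q,a\overline n),
\]
it suffices to prove that
\begin{equation}\label{eq:goal}
\E_q\sum_{\substack{n\le N\\(n,q)=1}}|E_D(\beta;q,a_q\overline n)|
\ll xQ^{-1}D^{-c}.
\end{equation}
If $Q\le4N$, each class modulo $q$ occurs $O(N/Q)$ times in the inner sum,
and \eqref{eq:goal} follows from the Cauchy--Schwarz inequality and Lemma
\ref{lem2}.

Suppose then that $Q>4N$. Let $K$ be the least odd integer with $K\ge2M/Q$,
and let $L=\lfloor Q/(2N)\rfloor$. As $Q>N\ge x^{1/4}$, we have
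\[
K\le4M/Q\le M/N\le x^{2\sigma}\le Q^\kappa .
\]
By \eqref{eq:sizes}, $K$ is large, $K\ge D$ and $L\le K^{31/30}$. So
\eqref{eq:par} holds.

Put $\mc E_q(m)=K^{-1}E_D(\beta;q,m)$ on the support of $\one_q$, and
$\mc E_q(m)=0$ elsewhere. The classes $a_q\overline n$ in \eqref{eq:goal}
are distinct. Each contains $\gg K$ integers $m\in[1,M]$, and for these
$\|a_q\overline m/q\|\le N/q\le1/(2L)$, so that $\nu_q(m)\ge L/3$. The left
side of \eqref{eq:goal} is therefore
\[
\ll\frac ML\,\E_q\ip{\nu_q}{|\mc E_q|}
\ll\frac xQ\,\E_q\ip{\nu_q}{|\mc E_q|}.
\]

Since $M\le QK/2$, for $1\le m\le M$ the number $KT_q\beta(m)$ is the sum of
$\beta$ over the whole class of $m$ modulo $q$. Hence
\begin{equation}\label{eq:dec}
\mc E_q=T_q\Pi'\beta+U_q\quad\text{on the support of }\one_q,
\end{equation}
where
\[
U_q=T_q\Pi\beta-\frac1{K\phi(q)}\sum_{\substack{\chi\bmod q\\C(\chi)\le D}}
\Bigl(\sum_m\beta_m\chi(m)\Bigr)\overline{\chi^*}
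\]
and $\chi^*$ is the primitive character inducing $\chi$. There are at most
$D^2$ such characters, and each $\chi^*$ is a combination of exponentials of
mass at most $D$. Also $M/(K\phi(q))\ll\log x\ll K$. By \eqref{eq:mass},
$U_q$ is a combination of exponentials of mass $O(R^2+K^4)$, so $|U_q|^2$ is
tame. Lemma \ref{lem7}, followed by \eqref{eq:dec}, Lemma \ref{lem2} and
\eqref{eq:minor}, gives
\begin{align*}
\E_q\ip{\nu_q}{|U_q|^2}&=\E_q\ip{\one_q}{|U_q|^2}+O(K^{-10})\\
&\ll\E_q\|\mc E_q\|_2^2+\E_q\|T_q\Pi'\beta\|_2^2+K^{-10}
\ll D^{-c_1}+K^{-1}.
\end{align*}
By \eqref{eq:dec}, Lemma \ref{lem8} and the Cauchy--Schwarz inequality,
\[
\E_q\ip{\nu_q}{|\mc E_q|}\ll K^{-1/120}+D^{-c_1/2}\ll D^{-c}.
\]
This establishes \eqref{eq:goal}, and with it Theorem \ref{thm1}. \qed

\section{Proofs of Theorems \ref{thm2} and \ref{thm3}}

In this section $D=(\log x)^{(A+3)/c}$. We write $P^+(n)$ and $P^-(n)$ for
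the largest and least prime factors of $n$, with the conventions $P^+(1)=1$
and $P^-(1)=\lfloor x\rfloor$.

\begin{proof}[Proof of Theorem \ref{thm2}]
We first dispose of the characters $\chi\bmod q$ with $1<C(\chi)\le D$. Let
$z_0=\exp(\sqrt{\log x})$. The number of $\ell\le x$ with $P^+(\ell)\le z_0$
is $O(x\exp(-\frac12\sqrt{\log x}))$. Write each remaining $\ell$ in the
support of $\gamma$ as $pm$ with $p=P^+(\ell)$. For fixed $m\le x/z_0$, the
variable $p$ runs over the primes in a subinterval of $(z_0,x/m]$, and only
$O(\log x)$ primes divide $q$. The Siegel--Walfisz theorem thus gives
\[
\sum_\ell\gamma_\ell\chi(\ell)\ll_Bx(\log x)^{-B}
\]
for every $B$. There are at most $D^2$ such characters, so it suffices to
prove \eqref{eq:BV} with $E_D$ in place of $E_1$.

Put $N_0=x^{1/2-\sigma/2}$, and let $\mc B$ be the set of $n$ with
\[
P^+(n)\le z,\qquad N_0<n\le N_0P^-(n).
\]
Any $\ell>N_0$ with $P^+(\ell)\le z$ factors uniquely as $\ell=mn$ with
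$n\in\mc B$ and $P^+(m)\le P^-(n)$: multiply the prime factors of $\ell$ in
decreasing order until the product exceeds $N_0$. For the integers with no
prime factor $>z$, this gives $\gamma=\gamma'+\gamma''$, where $\gamma'$ is
the restriction of $\gamma$ to $[1,N_0]$ and
\[
\gamma''_\ell=\sum_{\substack{mn=\ell,\ n\in\mc B\\P^+(m)\le P^-(n)}}1
\qquad(\ell\le x).
\]
For the integers with no prime factor $\le z$, we apply the same
factorization to the divisors $t>N_0$ in the formula
$\gamma_\ell=\sum_{t\mid\ell,\,P^+(t)\le z}\mu(t)$, and sum over the
cofactor $t/n$. We obtain $\gamma=\gamma'+\gamma''$ with
\[
\gamma'_\ell=\sum_{\substack{n\mid\ell,\ n\le N_0\\P^+(n)\le z}}\mu(n),
\qquad
\gamma''_\ell=\sum_{\substack{mn=\ell,\ n\in\mc B\\P^-(n)\le P^-(m)}}\mu(n)
\qquad(\ell\le x).
\]
The indicator function of an interval has $E_D\ll D^2$. In both cases,
therefore, $E_D(\gamma',q)\ll D^2N_0\ll x^{1-\sigma/4}Q^{-1}$, which is
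acceptable.

In $\gamma''$ we split $n$ into $O(\log x)$ ranges $N/2<n\le N$ with
$2N_0\le N\le2N_0z$. In such a range $m\le M=2x/N$, and
\[
x^{1/2+\sigma/2-\delta}\le M\le x^{1/2+\sigma/2}.
\]
Two conditions link $m$ and $n$, namely $n\le\lfloor x/m\rfloor$ and the
inequality between prime factors. Each has the form $u\le v$, where $u$ and
$v$ are integers in $[1,x]$, one depending only on $m$ and the other only on
$n$. The indicator of $u\le v$ is
\[
\int_0^1e(\theta v)\,e(-\theta u)\sum_{0\le j\le x}e(-\theta j)\,d\theta,
\]
so each condition is removed at the cost of a factor $O(\log x)$. We now
apply Theorem \ref{thm1} with $2x$ in place of $x$ and $\eps=\sigma/4$. This
gives
\[
\sum_{q\in S_f(Q)}E_D(\gamma'',q)\ll xQ^{1/d-1}(\log x)^3D^{-c}
=xQ^{1/d-1}(\log x)^{-A}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Given a large $Q$, define $x$ by $Q=x^{1/2+\sigma/100}$, so that
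$x\le Q^{2-\delta}$. Let $M=x^{1/2+\sigma}$ and $N=x/M$. Let $\beta$ and
$\alpha$ be the indicator functions of the primes up to $M$ and $N$. Let
$q\in S_f(Q)$ and $(a,q)=1$. By the Siegel--Walfisz theorem, the number of
solutions of
\[
p_1p_2\equiv a\pmod q,\qquad p_1\le M,\quad p_2\le N
\]
is
\[
(1+o(1))\frac{\pi(M)\pi(N)}{\phi(q)}+E_D(\alpha*\beta;q,a).
\]
If there is no solution for some $a$, then
$E_D(\alpha*\beta,q)\gg xQ^{-1}(\log x)^{-2}$. By Theorem \ref{thm1} with
$\eps=\sigma$, this happens for $O(Q^{1/d}(\log Q)^{-A})$ members of
$S_f(Q)$. Summing over $Q=2^j\ll X^d$ gives the theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bak1} R.~C.~Baker, \textit{Primes in arithmetic progressions to
spaced moduli}, Acta Arith. \textbf{153} (2012), 133--159.

\bibitem{bak3} R.~C.~Baker, \textit{Primes in arithmetic progressions to
spaced moduli. III}, Acta Arith. \textbf{179} (2017), 125--132.

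\bibitem{ber} V.~Bergelson, \textit{Weakly mixing PET}, Ergodic Theory
Dynam. Systems \textbf{7} (1987), 337--349.

\bibitem{bfi} E.~Bombieri, J.~B.~Friedlander and H.~Iwaniec, \textit{Primes
in arithmetic progressions to large moduli}, Acta Math. \textbf{156} (1986),
203--251.

\bibitem{dra} S.~Drappeau, \textit{Th\'eor\`emes de type Fouvry--Iwaniec
pour les entiers friables}, Compos. Math. \textbf{151} (2015), 828--862.

\bibitem{ell} P.~D.~T.~A.~Elliott, \textit{Primes in short arithmetic
progressions with rapidly increasing differences}, Trans. Amer. Math. Soc.
\textbf{353} (2001), 2705--2724.

\bibitem{fkm} \'E.~Fouvry, E.~Kowalski and Ph.~Michel, \textit{An inverse
theorem for Gowers norms of trace functions over $\mathbf F_p$}, Math. Proc.
Cambridge Philos. Soc. \textbf{155} (2013), 277--295.

\bibitem{fr} \'E.~Fouvry and M.~Radziwi{\l}{\l}, \textit{Level of
distribution of unbalanced convolutions}, Ann. Sci. \'Ec. Norm. Sup\'er.
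\textbf{55} (2022), 537--568.

\bibitem{gt1} B.~Green and T.~Tao, \textit{The primes contain arbitrarily
long arithmetic progressions}, Ann. of Math. \textbf{167} (2008), 481--547.

\bibitem{gt2} B.~Green and T.~Tao, \textit{The quantitative behaviour of
polynomial orbits on nilmanifolds}, Ann. of Math. \textbf{175} (2012),
465--540.

\bibitem{kmpww} D.~Kosz, M.~Mirek, S.~Peluse, R.~Wan and J.~Wright,
\textit{The multilinear circle method and a question of Bergelson},
arXiv:2411.09478.

\bibitem{kmt} B.~Krause, M.~Mirek and T.~Tao, \textit{Pointwise ergodic
theorems for non-conventional bilinear polynomial averages}, Ann. of Math.
\textbf{195} (2022), 997--1109.

\bibitem{liu} B.~Liu, \textit{On a complete written proof of the Generalized
Riemann Hypothesis for Dirichlet $L$-functions}, arXiv:2611.38136.

\bibitem{may} J.~Maynard, \textit{Primes in arithmetic progressions to large
moduli III: Uniform residue classes}, arXiv:2006.08250.

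\bibitem{mer} J.~Merikoski, \textit{On the largest square divisor of shifted
primes}, Acta Arith. \textbf{196} (2020), 349--386.

\bibitem{mp} H.~Mikawa and T.~P.~Peneva, \textit{Primes in arithmetic
progressions to spaced moduli}, Arch. Math. \textbf{84} (2005), 239--248.

\bibitem{mir} M.~Mirek, \textit{The circle method and pointwise ergodic
theorems}, arXiv:2602.11344.

\bibitem{mont} H.~L.~Montgomery, \textit{Topics in Multiplicative Number
Theory}, Lecture Notes in Math. 227, Springer, 1971.

\bibitem{mm} C.~J.~Moreno and O.~Moreno, \textit{Exponential sums and Goppa
codes. I}, Proc. Amer. Math. Soc. \textbf{111} (1991), 523--531.

\bibitem{pas} A.~Pascadi, \textit{Smooth numbers in arithmetic progressions
to large moduli}, arXiv:2304.11696.

\bibitem{tz} T.~Tao and T.~Ziegler, \textit{The primes contain arbitrarily
long polynomial progressions}, Acta Math. \textbf{201} (2008), 213--305.

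\bibitem{two} \textit{Uniform distribution of products of two primes in
arithmetic progressions and applications to binary additive problems},
preprint, arXiv:2612.33502.

\bibitem{yan} Z.~Yang, \textit{Smooth numbers in simultaneous arithmetic
progressions}, arXiv:2611.01522.

\bibitem{zha} Y.~Zhang, \textit{Bounded gaps between primes}, Ann. of Math.
\textbf{179} (2014), 1121--1174.

\end{thebibliography}
\end{document}
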